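# Validity of Whitham averaging for general periodic waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whitham's method predicts that a slowly modulated nonlinear periodic wave evolves according to a first-order quasilinear system. We prove this for regular families of periodic waves of any amplitude, in any space dimension. The equations covered include generalized KdV, nonlinear Klein–Gordon, nonlinear Schrödinger and reaction–diffusion equations. Neither integrability nor a gauge symmetry is required.

Every analytic solution of the Whitham system is followed by exact solutions for times of order $1/\varepsilon$, with uniform error $O(\varepsilon)$, even if the waves are unstable. For Hamiltonian equations with spectrally stable waves and a hyperbolic Whitham system, this holds up to the breaking time, and every smooth solution of the Whitham system is a limit of exact solutions. An example shows that without such hypotheses the approximation can fail at a finite slow time.

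## 1. Introduction

Maltsev [Ma] studies the Hamiltonian structure of the Whitham system attached to a "complete regular family" of waves. As in most of the theory begun by Whitham [Wh] and Dubrovin–Novikov [DN], the link between this system and the original equation is formal. The basic question is whether true solutions follow it. The difficulty is that the wave has amplitude $O(1)$, so errors may grow like $e^{Ct}$, while the modulation needs times $t\sim1/\varepsilon$.

To our knowledge, the best previous results are the following.

- **Integrable equations.** Inverse scattering gives a detailed justification, including multiphase regions [LL, DVZ].
- **Formal and linear results.** There are asymptotic solutions with small residual [DM]. The Whitham speeds describe the spectrum of a single wave near the origin [JZ, BNR].
- **Plane waves.** Nonlinear validity is known for waves that a gauge symmetry turns into constants. See [Gé, DS, BKS, HRS] for analytic data and short slow times, and [BKZ] for defocusing NLS up to breaking. The general problem is described as intractable in [BKS, BKZ], and a model of it is solved in [DKS].
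- **Other special cases.** Stable reaction–diffusion wave trains are treated in [DSSS]. Lebeau [Le] analysed expansions of this kind, and their instability, for $\Box u+u^p=0$; we claim no priority for that equation. Bukieda and de Rijk [BR] recently proved nonlinear stability of a single cnoidal wave under small localized perturbations.

Theorems A and B below give nonlinear validity for general families, with modulations of size $O(1)$. The proof has two main ingredients.

1. The full WKB series has Gevrey-1 growth. If the Whitham system is hyperbolic, this holds on its whole interval of existence.
2. For Hamiltonian equations, spectral stability of the individual waves forces subexponential growth along the modulated wave.

The idea of playing an exponentially small residual against Gronwall's inequality is taken from Gérard [Gé], and uses analytic symbols [BK]. We also use Nagumo's norms, Ovsyannikov's estimate, and an iteration in the style of Grenier [Gr].

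The results concern prepared initial data, which differ from the leading-order ansatz by $O(\varepsilon)$. They allow one nonlinear phase and any number of symmetry phases. Genuinely quasiperiodic waves, and the harmonic and soliton edges of a family, are not covered.

## 2. Setting and results

### The equations

Consider real systems on $\mathbb R^d$ of the form
$$u_t=F[u]:=P(\partial_x)u+\sum_{j=1}^dB_j(u)\,\partial_{x^j}u+B_0(u).\tag{1}$$
Fix integer weights $\nu_i$, one for each component. Put $\mathsf H^s=\prod_iH^{s+\nu_i}(\mathbb R^d)$, with norm $\|\cdot\|_s$, and $H^\infty=\bigcap_s H^s$. Fix an integer $s_0\ge1$ with $s_0+\nu_i>m+d$ for all $i$, where $m$ is the number of phases introduced below.

**(E)** $P$ is a constant-coefficient differential operator, bounded from $\mathsf H^r$ to $\mathsf H^0$ for an integer $r\ge1$, and $\langle Pv,v\rangle_0\le C\|v\|_0^2$. The maps $B_0,\dots,B_d$ are real analytic on an open set $O$. The matrices $B_1,\dots,B_d$ are symmetric, and they vanish unless all $\nu_i$ are equal. The $i$-th component of $B_0$ depends only on those $u_l$ with $\nu_l\ge\nu_i$.

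Theorem B also uses a Hamiltonian structure.

**(H)** $F[u]=J(Mu+\Pi'(u))$, where $J$ and $M$ are constant-coefficient differential operators, respectively skew-symmetric and symmetric in $L^2$. The smooth function $\Pi$ depends only on components with $\nu_i\ge0$, and
$$c\|v\|_1^2-C\|v\|_0^2\le\langle Mv,v\rangle_{L^2}\le C\|v\|_1^2 .$$
Either $B_1=\dots=B_d=0$, or $P$ is elliptic of order $r\ge2$.

With any analytic nonlinearity, both conditions hold for:

- $u_t+u_{xxx}=\Pi'(u)_x$, with $\nu=0$ and $r=3$;
- $iu_t+\Delta u=g(|u|^2)u$, with $\nu=0$ and $r=2$;
- $\phi_{tt}-\Delta\phi+\Pi'(\phi)=0$, with $u=(\phi,\phi_t)$, $\nu=(0,-1)$ and $r=1$.

Condition (E) also covers the Zakharov–Kuznetsov, Kuramoto–Sivashinsky and reaction–diffusion equations.

### The waves

Let $a=(k,p)$ range over an open set $\mathcal A\subset\mathbb R^{md}\times\mathbb R^q$. Let $\Phi(\theta,a)\in O$ and $\omega(a)\in\mathbb R^m$ be real analytic, with $\theta\in\mathbb T^m=(\mathbb R/2\pi\mathbb Z)^m$. Suppose that the *waves*
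$$\Phi(kx+\omega(a)t+\theta_0,\,a),\qquad \theta_0\in\mathbb T^m,$$
solve (1).

The main case is $m=1$. In general, every phase except possibly $\theta^1$ must be a *symmetry phase*: $\partial_{\theta^l}\Phi=\Theta_l\Phi$, where the groups $e^{s\Theta_l}$ are symmetries of (1). The matrices $\Theta_l$ are skew-symmetric and commute with each other and with $\operatorname{diag}(\nu_i)$. A *profile* is a function on $\mathbb T^m$ satisfying the same relations $\partial_{\theta^l}U=\Theta_lU$.

Let $\mathcal X$ and $\mathcal Y$ be the spaces of profiles in $\prod H^{s_0+r+\nu_i}(\mathbb T^m)$ and $\prod H^{s_0+\nu_i}(\mathbb T^m)$. Let $L(a):\mathcal X\to\mathcal Y$ be the linearization at $\Phi$ of
$$U\mapsto\omega\cdot\partial_\theta U-F[U]\big|_{\partial_{x^j}=k_j\cdot\partial_\theta}.$$
Then $L\Phi_\theta=0$ and $L\Phi_p=-\omega_p\cdot\Phi_\theta$. Put $Z=\operatorname{span}(\Phi_\theta,\Phi_p)$. We call the family *regular* if the following holds.

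**(R)** For each $a$, the operator $L$ is Fredholm of index zero, $\dim Z=m+q$, and $LV\in Z$ implies $V\in Z$.

Thus the family accounts for the whole generalized kernel of $L$. This is the usual nondegeneracy condition of modulation theory. Section 8 verifies it in examples and compares it with [Ma].

### The Whitham system

Write $X=\varepsilon x$, $T=\varepsilon t$, $\nabla=\nabla_X$ and $\partial=(\partial_T,\nabla)$. If $u=\Phi(S/\varepsilon,a(X,T))$ with $\nabla S=k$ and $S_T=\omega(a)$, then
$$u_t-F[u]=\varepsilon\big(\Phi_aa_T-\Gamma(a)\nabla a\big)+O(\varepsilon^2)$$
for a linear map $\Gamma(a)$ with values in $\mathcal Y$. The Whitham system says that this discrepancy can be removed by correcting the profile and the frequency:
$$k_T=\nabla\omega(a),\qquad \Phi_aa_T-\Gamma(a)\nabla a\in\operatorname{Ran}L+\operatorname{span}\Phi_\theta .\tag{2}$$

By (R), the operator
$$\mathcal M(a)(V,\Omega,\dot p)=\big(LV+\Omega\cdot\Phi_\theta+\dot p\cdot\Phi_p,\ \langle V,\Phi_\theta\rangle_{L^2},\ \langle V,\Phi_p\rangle_{L^2}\big)\tag{3}$$
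from $\mathcal X\times\mathbb R^{m+q}$ to $\mathcal Y\times\mathbb R^{m+q}$ is injective and has index zero. It is therefore invertible. Since $LZ\subset\operatorname{span}\Phi_\theta$, system (2) is equivalent to a quasilinear system with analytic coefficients,
$$a_T=W(a)\nabla a=\sum_jW^j(a)\,\partial_{X^j}a.\tag{4}$$

Call a field with values in $\mathbb C^{md+q}$ *admissible* if its $k$-component is curl-free. For $d=1$ this is no condition.

A *modulation* on $[0,T_1]$ is a smooth admissible solution $a$ of (4), with values in a compact set $\mathcal K\subset\mathcal A$ and with $\nabla a\in C([0,T_1];H^\infty)$. It has a phase $S$ with $\nabla S=k$ and $S_T=\omega(a)$. It is *analytic* if
$$\|\partial^\alpha a(T)\|_{L^2}\le C^{|\alpha|}|\alpha|!\qquad(|\alpha|\ge1,\ 0\le T\le T_1).\tag{5}$$
An initial value is analytic if its $X$-derivatives satisfy (5). Every admissible analytic initial value with range in a compact subset of $\mathcal A$ generates an analytic modulation for some time (Section 7).

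We call (4) *hyperbolic* if it is symmetrizable on admissible fields. This means that there are smooth matrices $\Sigma(a)=\Sigma(a)^t>0$ and $\tilde W^j(a)$ such that each $\Sigma\tilde W^j$ is symmetric and $\tilde W(a)\nabla b=W(a)\nabla b$ for all admissible $b$. For $d=1$, strict hyperbolicity suffices.

If the wave vector of the first phase is nonzero, a wave has the form $w(t)=\mathcal T_tw(0)$, where $\mathcal T_t$ is a one-parameter group of translations and symmetries. We call such a wave *spectrally stable* if the linearization of (1) in this moving frame has no spectrum in $\operatorname{Re}\lambda>0$. The spectrum may be taken on either $\mathsf H^0$ or $\mathsf H^1$.

### Results

**Theorem A.** *Assume (E) and (R). Let $a$ be an analytic modulation on $[0,T_1]$, and fix an integer $\ell\ge0$. There are $T_*\in(0,T_1]$, constants $c,C>0$, and a bounded smooth phase shift $S_1(X,T)$ vanishing at $T=0$, all independent of $\varepsilon$, with the following property. For all small $\varepsilon>0$, equation (1) has a solution $u^\varepsilon$ with*
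$$\sup_{0\le t\le T_*/\varepsilon}\Big\|u^\varepsilon-\Phi\Big(\frac S\varepsilon+S_1,\ a\Big)\Big|_{X=\varepsilon x,\ T=\varepsilon t}\Big\|_{C_b^\ell(\mathbb R^d_x)}\le C\varepsilon .\tag{6}$$
*More precisely, let $\bar u$ be the truncated WKB series of Proposition 1, and let $s=s_0+\ell$. Every solution with $\|u(0)-\bar u(0)\|_s\le e^{-C/\varepsilon}$ exists on $[0,T_*/\varepsilon]$ and satisfies $\|u(t)-\bar u(t)\|_s\le e^{-c/\varepsilon}$ there.*

**Theorem B.** *Assume (E), (R) and (H), and let (4) be hyperbolic. Let $a$ be a modulation on any interval $[0,T_1]$, with analytic initial value. Suppose that the waves with parameters in $\mathcal K$ are spectrally stable. Then the conclusions of Theorem A hold with $T_*=T_1$.*

**Corollary C.** *Assume (E), (R), (H) and hyperbolicity. Let $a$ be any modulation on $[0,T_1]$, not necessarily analytic. Suppose that the waves with parameters in a neighbourhood of $\mathcal K$ are spectrally stable. Then there are solutions $u^\varepsilon$ on $[0,T_1/\varepsilon]$ and phases $S^\varepsilon$ such that $S^\varepsilon-S\to0$ in $C_b^1$ and $u^\varepsilon-\Phi(S^\varepsilon/\varepsilon,a)\to0$ uniformly.*

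**Proposition D.** *Under (E) and (R) alone, one cannot always take $T_*=T_1$. This remains so if the error in (6) is only required to tend to zero and the phase is arbitrary.*

Suppose $m=1$ and $k\ne0$. Then (6) and nonstationary phase show that every local density of $u^\varepsilon$ of order at most $\ell$ converges weakly in $(X,T)$ to its $\theta$-average. The phase $S$ and the averages of conserved densities are the variables of the averaged Poisson bracket in [Ma]. So the averaged Hamiltonian system is an actual limit of the original dynamics.

Write $\operatorname{Res}(u)=u_t-F[u]$. Both theorems rest on the following construction, proved in Sections 3 and 4.

**Proposition 1.** *Assume (E) and (R), and let $a$ be an analytic modulation on $[0,T_1]$. There are $c>0$, $T_0\in(0,T_1]$, a phase shift $S_1$ as in Theorem A, and, for small $\varepsilon$, functions $\bar u$ on $\mathbb R^d\times[0,T_0/\varepsilon]$ such that:*

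1. *every $(x,t)$-derivative of $\bar u$ is bounded uniformly in $\varepsilon$;*
2. *$\bar u-\Phi(S/\varepsilon+S_1,a)=O(\varepsilon)$ in every $C^\ell_b$;*
3. *$\|\operatorname{Res}(\bar u)\|_s\le C_se^{-c/\varepsilon}$ for every $s$.*

*If (4) is hyperbolic, one can take $T_0=T_1$.*

## 3. The WKB equations

We first replace the norms of $\mathcal X$ and $\mathcal Y$ by the analytic norms $\sum_\beta\varrho^{|\beta|}\|\partial_\theta^\beta U\|/\beta!$, for a small $\varrho>0$. The operator $\mathcal M(a)$ remains invertible for $a$ near $\mathcal K$.

To see this, let $\tau_y$ be translation in $\theta$. The operator $\tau_y\mathcal M(a)\tau_{-y}$ is (3) with $\Phi(\cdot+y,a)$ in place of $\Phi$. In the original norms, it and its inverse are therefore holomorphic in $(a,y)$ near $\mathcal K\times\{0\}$. Now differentiate
$$\tau_y\mathcal M^{-1}=(\tau_y\mathcal M\tau_{-y})^{-1}\tau_y$$
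at $y=0$. Leibniz's rule and Cauchy's estimates bound $\mathcal M^{-1}$ in the new norms when $\varrho$ is small. From now on $\mathcal X,\mathcal Y$ denote the new spaces, complexified.

For $u=U(S/\varepsilon,X,T)$, the residual is the value at $\theta=S/\varepsilon$ of
$$\mathcal N(U,S,\varepsilon)=(S_T\cdot\partial_\theta+\varepsilon\partial_T)U-F[U]\big|_{\partial_{x^j}=S_{X^j}\cdot\partial_\theta+\varepsilon\partial_{X^j}}.$$
We fix an order of the factors in each mixed derivative. Then $\mathcal N$ and $\Gamma$ make sense even before $k$ is known to be a gradient.

Bold letters denote formal power series in $\varepsilon$. We seek $\mathbf a=(\mathbf k,\mathbf p)=a+\varepsilon a_1+\cdots$ and $\mathbf w=(\mathbf V,\boldsymbol\Omega)$, and put
$$\mathbf U=\Phi(\mathbf a)+\varepsilon\mathbf V,\qquad\nabla\mathbf S=\mathbf k,\qquad\mathbf S_T=\omega(\mathbf a)+\varepsilon\boldsymbol\Omega .\tag{7}$$
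The equations to be solved are
$$\mathbf k_T=\nabla\big(\omega(\mathbf a)+\varepsilon\boldsymbol\Omega\big),\qquad\mathcal N=0,\qquad\langle\mathbf V,\Phi_\theta(\mathbf a)\rangle=0,\qquad\langle\mathbf V,\Phi_p(\mathbf a)\rangle=0 .\tag{8}$$

Set $\mathbf z=(\partial\mathbf a,\mathbf w)$ and $\boldsymbol\zeta=((\varepsilon\partial)^\gamma\mathbf z)_{|\gamma|\le r}$. Call a *remainder* any expression
$$\sum_{1\le|\gamma|\le r}E_\gamma(\mathbf a)\,(\varepsilon\partial)^\gamma\mathbf z+\varepsilon\,Q(\mathbf a,\varepsilon\boldsymbol\zeta)[\boldsymbol\zeta,\boldsymbol\zeta].\tag{9}$$
Here $E_\gamma$ and $Q$ are bounded and holomorphic near $\mathcal K$ and $\mathcal K\times\{0\}$, with values in bounded linear and bilinear maps respectively.

Each slow derivative in $\mathcal N$ comes with a factor $\varepsilon$. By the chain rule, $\mathcal N=\mathcal G(\mathbf a,\varepsilon\boldsymbol\zeta)$ for a holomorphic $\mathcal Y$-valued map $\mathcal G$. The $\theta$-derivatives falling on $\mathbf V$ are absorbed by the passage from $\mathcal X$ to $\mathcal Y$. The profile equation gives $\mathcal G(\cdot,0)=0$. Taylor's formula in the second variable yields
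$$\varepsilon^{-1}\mathcal N=L\mathbf V+\boldsymbol\Omega\cdot\Phi_\theta+\Phi_a\mathbf a_T-\Gamma\nabla\mathbf a+\text{remainder},$$
with all coefficients evaluated at $\mathbf a$.

Substitute $\mathbf k_T$ from (8) and apply $\mathcal M(\mathbf a)^{-1}$. Then (8) is equivalent to
$$\mathbf a_T=W(\mathbf a)\nabla\mathbf a+\mathbf r_1,\qquad\mathbf w=\Xi(\mathbf a)\nabla\mathbf a+\mathbf r_2,\tag{10}$$
where $\Xi$ is holomorphic and $\mathbf r_1,\mathbf r_2$ are remainders. The $k$-component of (10) is exactly the first equation of (8).

## 4. Gevrey bounds and proof of Proposition 1

We solve (10) by contraction in a Banach space of formal series. In this space $\varepsilon\partial$ is small, and the solution operator of the linearized Whitham system gains one derivative.

### 4.1 Analytic norms

For Banach-valued $f$ on $\mathbb R^d$ and $\sigma>0$, define the space $G_\sigma$ by the norm
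$$[f]_\sigma=\sum_\alpha\frac{\sigma^{|\alpha|}}{\alpha!}\|\nabla^\alpha f\|_{H^{2d}} .$$
By convexity in $\sigma$,
$$\sum_j[\partial_{X^j}f]_\sigma=\partial_\sigma[f]_\sigma\le\frac{[f]_{\sigma'}}{\sigma'-\sigma}\qquad(\sigma<\sigma').\tag{11}$$

By (5), $a$ extends holomorphically to a complex neighbourhood of $\mathbb R^d\times[0,T_1]$ of uniform width, with values close to $\mathcal K$. Choose $\rho_0\in(0,1]$ small, and from now on let $\sigma\le\rho_0$ and $\operatorname{dist}(T,[0,T_1])\le\rho_0$. Then $T\mapsto\partial a(T)\in G_{\rho_0}$ is bounded and holomorphic.

Let $g$ be one of the finitely many holomorphic coefficient maps in (10). Let $g_n(a)$ be its $n$-linear Taylor coefficient at $a(X,T)$, or at $(a(X,T),0)$ in the case of $Q$. Cauchy's estimates bound $g_n(a)$ by $C^{n+1}$ on a fixed complex neighbourhood. Leibniz's rule then gives
$$\big[g_n(a)[f_1,\dots,f_n]\big]_\sigma\le C^{n+1}\prod_i[f_i]_\sigma\qquad(n\ge1).\tag{12}$$
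Here we used that when at most $2d$ derivatives are shared among the $f_i$, all factors but one receive at most $d$ and can be bounded in $L^\infty$. The same estimate holds when $g_n(a)$, $n\ge0$, is applied to the further linear or bilinear arguments occurring in (9) and (10).

### 4.2 The linearized Whitham system

Let
$$\mathcal Wb=W(a)\nabla b+(W'(a)b)\nabla a .$$
The $k$-component of $\mathcal Wb$ is the gradient $\nabla(\omega'(a)b)$. Let $\mathcal U(T,T')$ be the propagator of $b_T=\mathcal Wb$.

**Lemma 2.** *There is $K\ge1$ such that, for $\sigma'\le\rho_0$:*

*(i) For complex times, $\mathcal U(T,T'):G_{\sigma'}\to G_\sigma$ has norm at most $2$ if $\sigma'\ge\sigma+K|T-T'|$.*

*(ii) If (4) is hyperbolic and $0\le T'\le T\le T_1$, then on admissible fields it has norm at most $C$ if $\sigma'\ge\sigma e^{K(T-T')}$.*

*Proof.* (i) By (11), $\mathcal W:G_{\sigma'}\to G_\sigma$ has norm at most $C_0/(\sigma'-\sigma)$. Divide $[\sigma,\sigma']$ into $n$ equal parts. The $n$-th term of the Picard series then has norm at most
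$$\Big(\frac{C_0n}{\sigma'-\sigma}\Big)^n\frac{|T-T'|^n}{n!}\le\Big(\frac{eC_0|T-T'|}{\sigma'-\sigma}\Big)^n .$$
Take $K\ge2eC_0$.

(ii) Let $\|\cdot\|_\Sigma$ be the $H^{2d}$ norm weighted by $\Sigma(a)$. If $b$ is admissible and $b_T=W(a)\nabla b+g$, we may replace $W$ by $\tilde W$ and integrate by parts. This gives
$$\tfrac{d}{dT}\|b\|_\Sigma\le C\|b\|_\Sigma+C\|g\|_\Sigma .\tag{13}$$
The same estimate holds in every Sobolev norm. It is uniform under the addition of a small multiple of $\Delta b$, which preserves admissibility. So admissible $H^\infty$ solutions exist, by vanishing viscosity, and are unique.

For such a solution put
$$E_N(\sigma,T)=\sum_{|\alpha|\le N}\frac{\sigma^{|\alpha|}}{\alpha!}\|\nabla^\alpha b\|_\Sigma,$$
and apply (13) to each $\nabla^\alpha b$. The commutators $[\nabla^\alpha,W(a)]\nabla b$ contribute at most
$$C\Big(\sum_{\beta\ne0}\frac{\sigma^{|\beta|}}{\beta!}\|\nabla^\beta (W(a))\|_{C_b^{2d}}\Big)\sum_{|\gamma|<N}\sum_j\frac{\sigma^{|\gamma|}}{\gamma!}\|\nabla^\gamma\partial_{X^j}b\|_\Sigma\le C_1\sigma\,\partial_\sigma E_N .$$
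The other terms contribute at most $C_1E_N$. Hence
$$\partial_TE_N\le C_1\sigma\,\partial_\sigma E_N+C_1E_N .$$
Take $K\ge C_1$, integrate along $\sigma=\sigma'e^{-K(T-T')}$, and let $N\to\infty$. ∎

Put $I=[0,T_1]$ in the hyperbolic case, and $I=\{0\}$ otherwise. For complex $T$ define
$$\rho(T)=\max_{t\in I}\big(\rho_0e^{-2Kt}-2K|T-t|\big),\qquad h(\sigma,T)=\rho(T)-\sigma .$$
The function $\rho$ is $2K$-Lipschitz and equals $\rho_0e^{-2KT}$ on $I$. Also $h\le1$.

Consider functions $f$ such that, for each $\sigma>0$, the map $T\mapsto f(T)\in G_\sigma$ is holomorphic on $\{\rho>\sigma\}$. Define
$$|f|_n=\sup_{h(\sigma,T)>0}h(\sigma,T)^n\,[f(T)]_\sigma .$$
Apply (11) with step $h/(n+2)$, and Cauchy's formula in $T$ with radius $h/(2K(n+2))$. This gives Nagumo's inequality
$$|\partial f|_{n+1}\le C(n+1)|f|_n\qquad(n\ge0).\tag{14}$$

**Lemma 3.** *Let $n\ge2$, and let $f$ be admissible with $|f|_n<\infty$. The problem $b_T=\mathcal Wb+f$, $b(0)=0$, has a solution $b=\mathcal Sf$ with*
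$$|\mathcal Sf|_n+|\partial\mathcal Sf|_n\le C|f|_n,$$
*where $C$ is independent of $n$.*

*Proof.* For $T\in I$, put $b(T)=\int_0^T\mathcal U(T,T')f(T')\,dT'$. Write $h=h(\sigma,T)>0$. For $T'=T-\tau$,
$$h(\sigma e^{K\tau},T')=e^{K\tau}\big(\rho(T)e^{K\tau}-\sigma\big)\ge h+c\tau .$$
Lemma 2(ii) gives
$$[b(T)]_\sigma\le C|f|_n\int_0^\infty(h+c\tau)^{-n}d\tau\le\frac{C}{n-1}\,h^{1-n}|f|_n .\tag{15}$$
When $I=\{0\}$ there is nothing to prove in this step.

For each $t\in I$, extend $b$ to the disc $2K|T-t|<\rho(t)-\sigma$ by
$$b(T)=\mathcal U(T,t)b(t)+\int_t^T\mathcal U(T,T')f(T')\,dT' .$$
If $T'$ lies on the segment $[t,T]$ at distance $\tau$ from $T$, then
$$h(\sigma+K\tau,T')\ge\rho(t)-2K|T-t|-\sigma+K\tau .$$
By Lemma 2(i), the formula defines a holomorphic $G_\sigma$-valued solution on the disc. It agrees with $b$ on $I$ by uniqueness. If two such discs meet, their intersection is convex and contains an interval of $I$, so the extensions agree.

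Choosing for $t$ the maximizer in the definition of $\rho(T)$ gives (15) for complex $T$ as well. Thus $|b|_{n-1}\le C|f|_n/(n-1)$. Now apply (14). ∎

### 4.3 The fixed point

For $0<\mu\le1$, let $\mathcal B$ be the Banach space of series $\mathbf f=\sum_{j\ge0}\varepsilon^jf_j$ with
$$\|\mathbf f\|_{\mathcal B}=\sum_j\frac{\mu^j}{j!}\,|f_j|_{2j}<\infty .$$
Let $\mathcal B_+$ be the subspace where $f_0=0$. The following facts hold with constants independent of $\mu$.

- Estimate (12) holds in $\mathcal B$, because $(j_1+\dots+j_n)!\ge j_1!\cdots j_n!$. So the coefficient maps act analytically on a fixed small ball of $\mathcal B_+$.
- By (14) and $h\le1$, we have $\|\varepsilon\mathbf f\|_{\mathcal B}+\|\varepsilon\partial\mathbf f\|_{\mathcal B}\le C\mu\|\mathbf f\|_{\mathcal B}$.
- By Lemma 3, $\|\mathcal S\mathbf f\|_{\mathcal B}+\|\partial\mathcal S\mathbf f\|_{\mathcal B}\le C\|\mathbf f\|_{\mathcal B}$ for admissible $\mathbf f\in\mathcal B_+$.
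- $\|\partial a\|_{\mathcal B}\le C$.

Let $(\mathbf f,\mathbf g)$ lie in the closed ball of radius $\kappa$ in $\mathcal B_+$, with $\mathbf f$ admissible. Put
$$\mathbf b=\mathcal S\mathbf f,\qquad\mathbf a=a+\mathbf b,\qquad\mathbf w=\Xi(\mathbf a)\nabla\mathbf a+\mathbf g .$$
Then (10) becomes the fixed-point problem
$$\begin{aligned}\mathbf f&=\big(W(\mathbf a)-W(a)\big)\nabla\mathbf b+\big(W(\mathbf a)-W(a)-W'(a)\mathbf b\big)\nabla a+\mathbf r_1,\\ \mathbf g&=\mathbf r_2 .\end{aligned}\tag{16}$$

The right sides lie in $\mathcal B_+$. The first is admissible, since its $k$-component is
$$\nabla\big(\omega(\mathbf a)-\omega(a)-\omega'(a)\mathbf b+\varepsilon\boldsymbol\Omega\big).$$
The two explicit terms in (16) have norm $O(\kappa^2)$ and Lipschitz constant $O(\kappa)$. The series $\mathbf z$ and $\boldsymbol\zeta$ are bounded Lipschitz functions of $(\mathbf f,\mathbf g)$, uniformly in $\mu$. By (9), the remainders therefore have norm and Lipschitz constant $O(\mu)$.

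Choose $\kappa$ small, and then $\mu$ small. Then (16) is a contraction of the ball. Iteration from zero preserves reality, so the fixed point is real for real $(X,T)$.

Define $\mathbf U$ by (7), and put
$$\mathbf S=S|_{T=0}+\int_0^T\big(\omega(\mathbf a)+\varepsilon\boldsymbol\Omega\big)\,dT' .$$
By (8), $\nabla\mathbf S=\mathbf k$. So
$$\mathbf U=\Phi(a)+\sum_{j\ge1}\varepsilon^jU_j,\qquad\mathbf S=S+\sum_{j\ge1}\varepsilon^jS_j$$
solve $\mathcal N=0$ formally, and $\mathbf U-\Phi(a)$ and $\mathbf S_T-S_T$ lie in $\mathcal B_+$.

Let $T_0=T_1$ in the hyperbolic case, and $T_0=\min(T_1,\rho_0/4K)$ otherwise. For a small fixed $\sigma$, the function $h$ is bounded below on a complex neighbourhood of $[0,T_0]$. Hence, on $[0,T_0]$,
$$\|\partial^\alpha U_j\|_{L^2(\mathbb R^d;\mathcal X)}+\|\partial^\alpha S_j\|_{L^2}\le C_\alpha\,C_*^{\,j}\,j!,\tag{17}$$
with $C_*$ independent of $\alpha$.

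### 4.4 Truncation

Let $N=\lfloor1/(2eC_*\varepsilon)\rfloor$. For complex $|\lambda|\le e\varepsilon$, put
$$U^\lambda=\Phi(a)+\sum_{j=1}^N\lambda^jU_j,\qquad S^\lambda=S+\sum_{j=1}^N\lambda^jS_j .$$
For $j\le N$, consecutive terms of the sequence $|\lambda|^jC_*^jj!$ have ratio at most $1/2$. So both sums are $O(\varepsilon)$, and $S^\lambda-S-\lambda S_1=O(\varepsilon^2)$, in each norm of (17).

Consider $\mathcal N(U^\lambda,S^\lambda,\lambda)$. It is an analytic function of $a$, of $\lambda$, and of finitely many derivatives of $\lambda\,\partial a$, $U^\lambda-\Phi(a)$ and $S^\lambda-S$. It vanishes when these last three quantities vanish. It is therefore holomorphic on $|\lambda|\le e\varepsilon$ with values in each $H^s(\mathbb R^d;\mathcal Y)$, and bounded there uniformly in $\varepsilon$.

Its Taylor coefficients up to order $N$ are those of the formal series, so they vanish. By the Schwarz lemma, its norm at $\lambda=\varepsilon$ is at most $C_se^{-N}$.

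Put $\bar u=U^\varepsilon(S^\varepsilon/\varepsilon,X,T)$. The norm of $\mathcal Y$ controls every $\theta$-derivative in the supremum norm, and $\partial_x$ acts as $\nabla S^\varepsilon\cdot\partial_\theta+\varepsilon\nabla$. Hence
$$\|\operatorname{Res}(\bar u)\|_s\le C_s\,\varepsilon^{-d/2}e^{-N}.$$
This proves part 3 of Proposition 1, with $c=1/(4eC_*)$. Parts 1 and 2 follow from the bounds on the truncated sums. ∎

## 5. Proof of Theorem A

**Lemma 4.** *Let $s\ge s_0$. Let $\tilde u$ be smooth on $\mathbb R^d\times[0,t_1]$, with values in a compact subset of $O$, bounded $x$-derivatives, and residual continuous in $\mathsf H^s$. There are $\gamma,\delta>0$, depending only on $s$, the compact set and finitely many of the derivative bounds, with the following property. If*
$$D:=e^{\gamma t_1}\Big(\|u(0)-\tilde u(0)\|_s+\int_0^{t_1}\|\operatorname{Res}(\tilde u)\|_s\,dt\Big)<\delta,$$
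*then the solution $u$ of (1) exists on $[0,t_1]$ and $\|u-\tilde u\|_s\le D$ there.*

*Proof.* The difference $v=u-\tilde u$ solves
$$v_t=Pv+\sum_jB_j(\tilde u+v)\partial_jv+\sum_j\big(B_j(\tilde u+v)-B_j(\tilde u)\big)\partial_j\tilde u+B_0(\tilde u+v)-B_0(\tilde u)-\operatorname{Res}(\tilde u).$$
While $\|v\|_s\le\delta$, condition (E) and the standard Moser product and commutator estimates give
$$\tfrac d{dt}\|v\|_s\le\gamma\|v\|_s+\|\operatorname{Res}(\tilde u)\|_s .$$
Since $P$ commutes with Friedrichs mollifiers, existence, uniqueness and continuation follow from this estimate as for symmetric hyperbolic systems [Ka]. Gronwall's inequality concludes the proof. ∎

Apply Lemma 4 to $\bar u$ with $s=s_0+\ell$. The constant $\gamma$ is independent of $\varepsilon$. Let $c$ be the constant of Proposition 1, and take $T_*=\min(T_0,c/2\gamma)$. For data within $e^{-c/\varepsilon}$ of $\bar u(0)$ we get
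$$D\le C\varepsilon^{-1}e^{-c/(2\varepsilon)} .$$
Together with part 2 of Proposition 1 and Sobolev embedding, this proves Theorem A. ∎

## 6. Proof of Theorem B

By Lemma 8 below, $a$ is analytic. So Proposition 1 gives $\bar u$ on the whole interval $[0,T_1/\varepsilon]$. We now replace the crude rate $\gamma$ by an arbitrarily small one.

Call a *background* either one of the functions $\bar u$, or a wave with parameter in $\mathcal K$. Each derivative of a background is bounded, uniformly over all backgrounds. For a background $w$, let $\mathcal L_w=F'[w]$, and let $\mathcal R_w(t,\tau)$, $t\ge\tau$, be the propagator of $v_t=\mathcal L_wv$. By (E),
$$\|\mathcal R_w(t,\tau)\|_{s\to s}\le C_se^{C_s(t-\tau)} .\tag{18}$$

By (H) and the skew-symmetry of $J$,
$$\tfrac d{dt}\big\langle(M+\Pi''(w))v,v\big\rangle_{L^2}=\big\langle\partial_t(\Pi''(w))\,v,v\big\rangle_{L^2}\le C\|v\|_0^2 .$$
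Therefore
$$\|v(t)\|_1^2\le C\|v(\tau)\|_1^2+C(1+t-\tau)\sup_{[\tau,t]}\|v\|_0^2 .\tag{19}$$
The constants are independent of the background and of the times. Estimate (19) is what controls high frequencies.

**Lemma 5.** *If the wave $w$ is spectrally stable, then $\|\mathcal R_w(t,\tau)\|_{1\to1}\le C_\eta e^{\eta(t-\tau)}$ for every $\eta>0$. The constant does not depend on the phase $\theta_0$.*

*Proof.* The maps $\mathcal T_t$ are isometries of each $\mathsf H^s$. So (19) holds for the semigroup $e^{t\mathsf A}=\mathcal T_{-t}\mathcal R_w(t,0)$. We claim that
$$\|(\mathsf A-\lambda)v\|_1\ge c_\eta\|v\|_1\qquad(\operatorname{Re}\lambda\ge\eta).$$

Suppose not. Take $\|v_n\|_1=1$ and $\operatorname{Re}\lambda_n\ge\eta$ with $\|(\mathsf A-\lambda_n)v_n\|_1\to0$. By (18), $\operatorname{Re}\lambda_n$ is bounded. After passing to a subsequence there are two cases.

- If $\lambda_n$ converges, spectral stability gives $\|v_n\|_0\to0$.
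- If $|\lambda_n|\to\infty$, then $\|v_n\|_{1-r}\le C/|\lambda_n|$, and interpolation again gives $\|v_n\|_0\to0$.

On bounded time intervals, $e^{t\mathsf A}v_n=e^{t\lambda_n}v_n+o(1)$ in $\mathsf H^1$. Passing to the limit in (19) gives $e^{2\eta t}\le C$ for every $t$, which is absurd. This proves the claim.

Boundary points of the spectrum are approximate eigenvalues, so the half-plane $\operatorname{Re}\lambda\ge\eta$ contains none. Since it meets the resolvent set, it lies in that set, and the resolvent is bounded on it. The Gearhart–Prüss theorem [Pr] states that, on a Hilbert space, this implies $\|e^{t\mathsf A}\|\le C_\eta e^{\eta t}$.

Waves with different phases are conjugate under translations and symmetries, so the constant is the same for all of them. ∎

For $\mathcal K'\subset\mathcal K$, call a background *$(\mathcal K',\delta)$-slow* if, on every space-time ball of radius $1/\delta$, it is within $\delta$ of some wave with parameter in $\mathcal K'$.

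**Lemma 6.** *Let $\eta>0$. Suppose all waves with parameters in $\mathcal K'$ satisfy $\|\mathcal R(t,\tau)\|_{1\to1}\le C_0e^{\eta(t-\tau)}$. Then there are $\delta>0$ and $C_1$ such that all $(\mathcal K',\delta)$-slow backgrounds satisfy $\|\mathcal R(t,\tau)\|_{1\to1}\le C_1e^{2\eta(t-\tau)}$.*

*Proof.* Let $w$ be a slow background, and let $v_t=\mathcal L_wv$ on a time interval which we translate to $[0,t_*]$. The length $t_*$ is specified at the end.

Take $\chi\in C_c^\infty$ with $\sum_{n\in\mathbb Z^d}\chi(x-n)^2=1$, and put $\chi_n=\chi(x/R-n)$ for $R\ge1$. Then $\sum_n\|\chi_nv\|_s^2$ is equivalent to $\|v\|_s^2$, uniformly in $R$.

If $\delta$ is small in terms of $R$ and $t_*$, then $w$ is within $\delta$ of a wave $w_n$ on a unit neighbourhood of $\operatorname{supp}\chi_n$, for $0\le t\le t_*$. By interpolation with the uniform bounds, any fixed number of $x$-derivatives are close as well. We have
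$$g_n:=(\partial_t-\mathcal L_{w_n})(\chi_nv)=[\chi_n,\mathcal L_w]v+(\mathcal L_w-\mathcal L_{w_n})\chi_nv .$$
Each term of the commutator contains a derivative of $\chi_n$, and the supports have bounded overlap. So
$$\sum_n\|g_n\|_0^2\le\beta^2\|v\|_r^2,$$
where $\beta$ can be made arbitrarily small by taking $R$ large and then $\delta$ small.

Apply Duhamel's formula to each $\chi_nv$. Use the hypothesis for the initial value and (18) for the source. For $t\le t_*$ this gives
$$\|v(t)\|_0\le CC_0e^{\eta t_*}\|v(0)\|_1+C(t_*)\,\beta\,\|v(0)\|_r .$$
Use this bound for the part of $v(0)$ with frequencies $|\xi|\le\Lambda$, and (18) with $s=0$ for the rest:
$$\|v(t)\|_0\le\Big(CC_0e^{\eta t_*}+C(t_*)\big(\beta\Lambda^{r-1}+\Lambda^{-1}\big)\Big)\|v(0)\|_1 .$$
Given $t_*$, choose $\Lambda$ and then $\beta$ so that the second term in the bracket is at most $1$. By (19),
$$\|v(t_*)\|_1\le C(1+C_0)(1+t_*)^{1/2}e^{\eta t_*}\|v(0)\|_1,$$
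with $C$ independent of $t_*$. Take $t_*$ so large that the factor on the right is at most $e^{2\eta t_*}$. Iterate, using (18) on the last incomplete interval. ∎

**Proposition 7.** *For every $\eta>0$ and $s\ge1$, and all small $\varepsilon$,*
$$\|\mathcal R_{\bar u}(t,\tau)\|_{s\to s}\le C_{\eta,s}\,e^{\eta(t-\tau)}\qquad(0\le\tau\le t\le T_1/\varepsilon).$$

*Proof.* A wave whose parameter is close enough to $a_0\in\mathcal K$ is $(\{a_0\},\delta)$-slow. So Lemmas 5 and 6 and the compactness of $\mathcal K$ give the bound of Lemma 5 uniformly on $\mathcal K$, for every $\eta$.

Taylor expansion of the phase shows that, on a ball of radius $1/\delta$, the function $\bar u$ is within $O(\varepsilon/\delta^2)$ of a wave. Thus $\bar u$ is $(\mathcal K,\delta)$-slow for small $\varepsilon$. Lemma 6 now gives the case $s=1$.

For higher norms, let $N$ be a multiple of $r$. If $B_1=\dots=B_d=0$, put $\mathcal D=(\partial_x^\alpha)_{|\alpha|=N}$. Otherwise $P$ is elliptic, and we put $\mathcal D=\mathcal L_{\bar u}^{N/r}$. In both cases
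$$\|v\|_{N+1}\le C\|\mathcal Dv\|_1+C\|v\|_1,\qquad\|[\partial_t-\mathcal L_{\bar u},\mathcal D]v\|_1\le C\|v\|_N .$$
In the second case the commutator is $\partial_t\mathcal D$, which has order at most $N-r+1\le N-1$.

Apply the case $s=1$ to $v$ and to $\mathcal Dv$, and use $\|v\|_N\le\beta\|v\|_{N+1}+C_\beta\|v\|_1$. We obtain
$$\|v(t)\|_{N+1}\le C_{\eta,\beta}(1+t-\tau)e^{\eta(t-\tau)}\|v(\tau)\|_{N+1}+C_\eta\beta\int_\tau^te^{\eta(t-t')}\|v(t')\|_{N+1}\,dt' .$$
Choose $\beta$ with $C_\eta\beta\le\eta$. Gronwall's inequality gives growth rate at most $3\eta$. Since $\eta$ is arbitrary, interpolation gives the claim for all $s\ge1$. ∎

**End of the proof of Theorem B.** Let $c$ be the constant of Proposition 1, and choose $\eta$ with $\eta T_1<c/4$. Starting from $u_0=\bar u$, define
$$u_{n+1}=u_n+v_n,\qquad(\partial_t-\mathcal L_{\bar u})v_n=-\operatorname{Res}(u_n),\qquad v_n(0)=0 .$$
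Then
$$\operatorname{Res}(u_{n+1})=\mathcal L_{\bar u}v_n-\big(F[u_n+v_n]-F[u_n]\big),$$
and the operator $P$ cancels from the right side. So, for $s\ge s_0$ and small $u_n-\bar u$ and $v_n$,
$$\|\operatorname{Res}(u_{n+1})\|_s\le C_s\big(\|u_n-\bar u\|_{s+1}+\|v_n\|_{s+1}\big)\|v_n\|_{s+1}.$$
Proposition 7 gives
$$\sup_t\|v_n\|_s\le C_se^{c/(4\varepsilon)}\sup_t\|\operatorname{Res}(u_n)\|_s .$$
By induction, for each fixed $n$ and in every $\mathsf H^s$,
$$u_n-\bar u=O\big(e^{-3c/(4\varepsilon)}\big),\qquad\operatorname{Res}(u_n)=O\big(e^{-(1+n/2)c/\varepsilon}\big).$$

For small $\varepsilon$, Lemma 4 applies to $u_n$ with a constant $\gamma$ independent of $n$. Fix $n$ with $nc/2>\gamma T_1$, and note that $u_n(0)=\bar u(0)$. For data within $e^{-(\gamma T_1+c)/\varepsilon}$ of $\bar u(0)$, Lemma 4 gives $\|u-u_n\|_s=O(e^{-c/\varepsilon})$ on $[0,T_1/\varepsilon]$. ∎

## 7. Analytic and smooth modulations

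We use the abstract Cauchy–Kovalevskaya theorem [Ni] in the following form. Suppose that, for all $\sigma<\sigma'\le\sigma_0$, a map $\mathcal F$ is holomorphic from a ball of fixed radius in $G_{\sigma'}$ to $G_\sigma$, with bound and Lipschitz constant $C/(\sigma'-\sigma)$. Then $b_T=\mathcal F(b)$, $b(0)=0$, has a bounded holomorphic solution in $G_\sigma$ for $|T|<c(\sigma_0-\sigma)$. The constant $c$ depends only on $C$ and the radius.

Applied to $b=a-a(0)$, this gives the local existence of analytic modulations stated in Section 2.

**Lemma 8.** *If (4) is hyperbolic, a modulation with analytic initial value is analytic.*

This is a classical kind of statement, and we include the proof for our setting.

*Proof.* Each $b=\partial_{X^i}a$ is admissible and solves $b_T=\mathcal Wb$. Define $E_N$ as in Lemma 2, summed over $i$, and put $e_N=E_N-E_0$. The quantity $E_0$ is bounded by hypothesis.

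Suppose that $e_N\le1$ and $\sigma$ is small. For $g=W$ or $W'$, Faà di Bruno's formula gives
$$\sum_{1\le|\beta|\le N}\frac{\sigma^{|\beta|}}{\beta!}\|\nabla^\beta (g(a))\|_{H^{2d}}\le\sum_{n\ge1}C^{n+1}(\sigma E_N)^n\le C\sigma .$$
The computation in Lemma 2(ii), restricted to $1\le|\alpha|\le N$, now gives
$$\partial_Te_N\le C(\sigma\,\partial_\sigma e_N+e_N+\sigma),$$
with $C$ independent of $N$.

Initially $e_N=O(\sigma)$, uniformly in $N$. Integrate along $\sigma=\sigma_1e^{-CT}$ with $\sigma_1$ small. The bound $e_N<1$ then persists on $[0,T_1]$, so $\nabla a$ is bounded in some $G_\sigma$.

Finally, start the Cauchy–Kovalevskaya theorem at each time in $[0,T_1]$. By uniqueness of smooth solutions it reproduces $a$, and Cauchy's estimates give (5). ∎

**Proof of Corollary C.** The data $e^{\Delta/n}a(0)$ are analytic and admissible, and their difference from $a(0)$ tends to zero in every $H^s$. Solutions of symmetrizable hyperbolic systems depend continuously on their data on compact intervals of existence [Ka]. This applies to admissible solutions of (4), since the viscous approximation preserves admissibility as in Lemma 2.

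So for large $n$ these data generate modulations $a^{(n)}$ on $[0,T_1]$, with $a^{(n)}\to a$ uniformly. With $S^{(n)}(0)=e^{\Delta/n}S(0)$, we also have $S^{(n)}-S\to0$ in $C_b^1$. Apply Theorem B to each $a^{(n)}$. Let $n=n(\varepsilon)$ tend to infinity slowly enough, and put $S^\varepsilon=S^{(n)}+\varepsilon S_1^{(n)}$. ∎

## 8. Examples and a counterexample

### Checking regularity

Let $m=1$ and $\Phi_\theta\not\equiv0$, and suppose that the profile equation is a nonsingular ODE. Then $L$ is Fredholm of index zero. Suppose also that the parameters $p^i=\mathcal I^i(\Phi)$ are averages of conserved densities, as in Whitham's averaged conservation laws.

Conservation and translation invariance imply that the derivative of $\mathcal I^i$ at $\Phi$ annihilates $\operatorname{Ran}L$ and $\Phi_\theta$. Its value on $\Phi_{p^j}$ is $\delta^i_j$. Hence $\dim Z=1+q$, and $LV\in Z$ implies
$$LV+\Omega\,\Phi_\theta=0\quad\text{for some }\Omega\in\mathbb R.\tag{20}$$

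In the setting of [Ma], $\omega$ can be taken as a parameter, and completeness, read at each parameter value, says that $\ker L\subset Z$. Then (20) gives $V-\Omega\Phi_\omega\in\ker L$, so (R) holds. Thus (R) covers Maltsev's single-phase complete families with a minimal set of commuting integrals, when the profile ODE is nonsingular.

Condition (R) is automatic when the profile ODE has order $q+1$. In that case the solutions $(V,\Omega)$ of (20) on the line form a space of dimension $q+2$. It is spanned by $(\Phi_\theta,0)$, the pairs $(\Phi_{p^i},\omega_{p^i})$, and one solution with
$$V=\partial_\lambda\Phi(\lambda\theta,\lambda k,p)\big|_{\lambda=1}.$$
The last solution is unbounded, so every periodic $V$ lies in $Z$.

**Klein–Gordon.** In any dimension, Theorem A applies whenever $\omega^2\ne|k|^2$ and the waves are parametrized by $k$ and the wave action $p=\omega\langle\phi_\theta^2\rangle$.

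**Generalized KdV.** Theorem A applies whenever the waves are parametrized by $k\ne0$, $\langle\Phi\rangle$ and $\langle\Phi^2\rangle$. This holds, for example, at small nonzero amplitude. If in addition the Benjamin–Feir index is positive, the small waves are spectrally stable [ARS] and (4) is strictly hyperbolic [BMR]. So Theorem B and Corollary C apply to open families of waves of non-integrable equations.

### Proof of Proposition D

The example uses Shishkova's mechanism of delayed loss of stability [Sh]. For real $\alpha,\beta$ and complex $y,z$, consider on the line
$$\alpha_t=\beta_x,\qquad\beta_t=0,\qquad y_t=(\alpha+i)y+1,\qquad z_t=2iz .$$
Condition (E) holds with $r=1$, weight $1$ for $\beta$, and weight $0$ for the other components. Take the waves
$$\Phi=\big(\alpha,\ \beta,\ -(\alpha+i)^{-1},\ Ae^{i\theta}\big),\qquad\omega=2,\qquad p=(\alpha,\beta,A),\quad A>0 .$$

Here $L$ is $2\partial_\theta$ plus a compact operator, so it is Fredholm of index zero. The first two components of $LV$ have mean zero, and the last has no $e^{i\theta}$ mode. So $LV\in Z$ forces $LV=0$. Since $2\partial_\theta-(\alpha+i)$ is invertible, $\ker L=Z$. Thus (R) holds.

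The Whitham system is $\alpha_T=\beta_X$, $\beta_T=A_T=k_T=0$. It has the global analytic solution
$$\beta=\tanh X,\qquad\alpha=-3+T\operatorname{sech}^2X,\qquad A=k=1 .$$

Suppose that exact solutions follow it with uniform error $o(1)$ for $0\le T\le6$. At $x=0$, the exact $\alpha$ is affine in $T$. So it equals $\lambda s$, where $s=T-T_\varepsilon$, $\lambda\to1$ and $T_\varepsilon\to3$. The exact $y$ is bounded and satisfies $\varepsilon y_s=(\lambda s+i)y+1$. Hence
$$\varepsilon\Big[y\,e^{-(\lambda s^2/2+is)/\varepsilon}\Big]_{s=-2}^{s=2}=\int_{-2}^2e^{-(\lambda s^2/2+is)/\varepsilon}ds=\sqrt{\frac{2\pi\varepsilon}\lambda}\,e^{-1/(2\lambda\varepsilon)}+O(e^{-2\lambda/\varepsilon}).$$
The left side is $O(e^{-2\lambda/\varepsilon})$. Since $\lambda\to1$, this is a contradiction. ∎
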